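\documentclass[10pt]{amsart}

\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{coro}[thm]{Corollary}
\newtheorem{lema}[thm]{Lemma}
\newtheorem{propo}[thm]{Proposition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\An}{\mathbb{A}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Spherical means of critical order]{Endpoint maximal estimates for generalized spherical means
and the exact classes of almost everywhere convergence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Stein's generalized spherical means in $\RR^n$ of order $\beta=\frac1p-\frac{n-1}2$, $2\le p<\infty$,
without any symmetry assumption, and find the largest rearrangement invariant class on which they converge
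almost everywhere. For $p=2$, which in the plane is the endpoint of Bourgain's circular maximal theorem, this class
is a small Lebesgue space. In particular, circular means converge almost everywhere on $L^2\log L(\log\log L)^a$
if and only if $a>1$. For $2<p<\frac{2n}{n-1}$ the class is $L^{p,1}$ and the maximal operator is of restricted
weak type. For $p\ge\frac{2n}{n-1}$ the means of a continuous function can diverge almost everywhere.
The positive results come from a maximal estimate for the wave equation with no $\eps$-loss.
When $n\ge3$, a part of the range $2<p<\frac{2n}{n-1}$ relies on the recently announced local smoothing theorem.
\end{abstract}

\maketitle

\section{Preliminaries and statement of results} \label{sec:prel}

This paper takes up the study of generalized spherical means carried out for radial functions by Ciaurri, Nowak and
Roncal \cite{CNR}. There the radial theory served two purposes. It gave almost everywhere convergence to the initial
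data for the Euler--Poisson--Darboux equation, and it was used to predict what happens for arbitrary functions.
Here we treat arbitrary functions at the critical orders. The radial prediction turns out to be right along an open
segment of parameters and wrong at both of its ends, and we determine what is true at the ends.

Let $n\ge2$ and $\beta>(1-n)/2$. With $|D|=\sqrt{-\Delta}$, Stein's means are
$$
M^\beta f(x,t)=m_\beta(t|D|)f(x),\qquad
m_\beta(s)=2^{\beta+n/2-1}\Gamma(\beta+n/2)\frac{J_{\beta+n/2-1}(s)}{s^{\beta+n/2-1}}.
$$
The function $u=M^\beta f$ solves the Euler--Poisson--Darboux problem
\begin{equation}\label{EPD}
u_{tt}+\frac{2\beta+n-1}{t}\,u_t=\Delta u,\qquad u(\cdot,0)=f,\qquad u_t(\cdot,0)=0.
\end{equation}
For $\beta>0$, and in the sense of analytic continuation for the other orders,
\begin{equation}\label{kernel}
M^\beta f(x,t)=\frac{\Gamma(\beta+n/2)}{\pi^{n/2}\Gamma(\beta)}\int_{|y|<1}(1-|y|^2)^{\beta-1}f(x-ty)\,dy.
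\end{equation}
The order $\beta=0$ gives averages over spheres. Since $m_\beta$ is bounded and the kernel is supported in the
closed ball of radius $t$, the operator $M^\beta(\cdot,t)$ acts on $L^2_{\rm loc}$. To avoid trouble with null sets,
suprema and limits of $M^\beta f(x,t)$ are taken over rational $t$; see however Remark~\ref{rem:cont}. We write
$$
M^\beta_*f=\sup_{t>0}|M^\beta f(\cdot,t)|,\qquad \beta_p=\frac1p-\frac{n-1}2,\qquad q_n=\frac{2n}{n-1}.
$$

In the radial case the following is known. Part (a) is contained in \cite[Corollary 1.11]{CNR}, and part (b) is due to
Nowak, Roncal and Szarek \cite[Corollaries 1.5 and 1.6]{NRS}.

\begin{thm}[\cite{CNR,NRS}]\label{thm:rad}
Let $n\ge2$ and $2\le p<\infty$.
\begin{itemize}
\item[(a)] If $\beta>\beta_p$, then $M^\beta f(\cdot,t)\to f$ a.e.\ as $t\to0$, for each radial $f\in L^p_{\rm loc}$.
\item[(b)] Let $p\le q_n$. On radial functions, $M^\beta_*$ is $L^p$-bounded exactly when $\beta>\beta_p$, and
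for $\beta=\beta_p$ it is of restricted weak type $(p,p)$ but not of weak type $(p,p)$.
\end{itemize}
\end{thm}

For general functions, Stein \cite{Stein} proved $L^2$-boundedness when $\beta>\beta_2$. The progress for $p>2$
began with Bourgain's circular maximal theorem \cite{Bo2} and has since followed that on Sogge's local smoothing
conjecture; see \cite{MSS,MYZ,LSSY} and Roncal's survey \cite{Ro}. We state the critical local smoothing estimate
at unit frequency. Here and below $\An$ is an arbitrary but fixed annulus $\{C^{-1}\le|\xi|\le C\}$, and the
spectrum of a function is the support of its Fourier transform.

\begin{thm}[\cite{GWZ,OA}]\label{thm:LS}
Let $n\ge2$ and $\eps>0$. For $R\ge1$ and $f$ with spectrum in $\An$,
$$
\big\|e^{it|D|}f\big\|_{L^{q_n}(\RR^n\times[-R,R])}\lesssim R^{1/q_n+\eps}\|f\|_{q_n}.
$$
\end{thm}

For $n=2$ this is a theorem of Guth, Wang and Zhang \cite{GWZ}. For $n\ge3$ it was recently announced by OpenAI
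\cite{OA}, and an exposition is given in \cite{Wa}. Since \cite{OA} has not been refereed, we indicate
below exactly where it is used.

Theorem \ref{thm:LS} implies that $M^\beta_*$ is bounded on $L^p$ for $2\le p\le q_n$ and $\beta>\beta_p$, see
\cite[Proposition 4.1]{LSSY}. Because of the $\eps$, it gives nothing at $\beta=\beta_p$. Moreover, Fefferman's
Besicovitch set construction \cite{Fe} shows that the space-time estimate cannot hold without loss for any
$p>2$. As far as we know, the only non-radial result at the critical order is negative. Seeger, Tao and
Wright \cite{STW} proved that the circular maximal operator ($n=p=2$, $\beta_2=0$) is not of restricted weak type
$(2,2)$, although it is so on radial functions \cite{Le}. Thus the endpoint of the circular maximal theorem remained
to be found. For spheres in dimensions $n\ge3$ this was done by Bourgain \cite{Bo1}; see also \cite[Section 3]{RS}.

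Define
$$
\NN(f)=\|f\|_2+\sum_{k=0}^\infty2^{k/2}\big\|f\chi_{\{|f|>2^{2^k}\}}\big\|_2,
$$
and put
$$
\XX_2=\{f:\NN(f)<\infty\},\qquad \XX_p=L^{p,1}(\RR^n)\quad\text{for } p>2.
$$
On a bounded set, $\XX_2$ is the small Lebesgue space $L^{(2}$ of Fiorenza, see \cite{FK}, but we shall not need
this fact. Our main result reads as follows.

\begin{thm}\label{thm:main}
Let $n\ge2$, $2\le p<q_n$ and $\beta=\beta_p$.
\begin{itemize}
\item[(a)] If $p=2$, then $|\{M^\beta_*f>\lambda\}|\lesssim\NN(f/\lambda)^2$, uniformly in $f$ and $\lambda>0$.
\item[(b)] If $p>2$, then $M^\beta_*$ is bounded from $L^{p,1}(\RR^n)$ to $L^{p,\infty}(\RR^n)$.
\end{itemize}
In both cases $M^\beta f(\cdot,t)\to f$ a.e.\ as $t\to0$, for each $f$ which is locally in $\XX_p$.
\end{thm}

Neither the classes $\XX_p$ nor the range of $p$ can be enlarged.

\begin{thm}\label{thm:sharp}
Let $n\ge2$, $2\le p<\infty$ and $\beta=\beta_p$.
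\begin{itemize}
\item[(a)] Let $f$ be a finite measurable function with bounded support, and assume that $f\notin\XX_p$. There is
$g\in L^2$ with bounded support such that $|\{|g|>\lambda\}|\le|\{|f|>\lambda\}|$ for all $\lambda>0$ and
$$
\limsup_{t\to0}|M^\beta g(x,t)|=\infty\qquad\text{for a.a. } x\in[0,1]^n.
$$
\item[(b)] If $p\ge q_n$, there is a continuous periodic function $g$ such that this upper limit is infinite for
a.a.\ $x\in\RR^n$.
\end{itemize}
\end{thm}

For circular means we obtain in particular the following.

\begin{coro}\label{cor:circ}
Let $n=2$.
\begin{itemize}
\item[(a)] For $0<\lambda<1$ one has $|\{M^0_*\chi_E>\lambda\}|\lesssim\lambda^{-2}\log(e/\lambda)\,|E|$, and the
logarithm cannot be replaced by a function of smaller order.
\item[(b)] Let $w$ be positive and non-decreasing on $[0,\infty)$. The circular means converge a.e.\ for all $f$ with
$|f|^2w(|f|)\in L^1_{\rm loc}$ if and only if $\int_1^\infty\frac{ds}{s\,w(s)}<\infty$.
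\end{itemize}
\end{coro}

The next statement should be compared with Theorem \ref{thm:rad}. It settles the convergence problem for \eqref{EPD}
with $L^p$ data, $p\ge2$. Integrability beyond $q_n$ helps for radial data, but is of no use in general.

\begin{coro}\label{cor:ae}
Let $n\ge2$ and $\beta>(1-n)/2$.
\begin{itemize}
\item[(a)] Let $2\le p\le\infty$. Then $M^\beta f(\cdot,t)\to f$ a.e.\ for all $f\in L^p_{\rm loc}$ if and only if
$$
\beta>\max\Big\{\frac1p-\frac{n-1}2,\,-\frac{(n-1)^2}{2n}\Big\}.
$$
\item[(b)] Let $2\le p<\infty$. Then $M^{\beta_p}_*$ is of restricted weak type $(p,p)$ if and only if $2<p<q_n$.
\end{itemize}
\end{coro}

Both parts of Theorem \ref{thm:main} rest on the fact that the loss, unavoidable in the space-time estimate,
disappears for the maximal function. Let
$$
W_Rf(x)=\sup_{|t|\le R}\big|e^{it|D|}f(x)\big|.
$$

\begin{thm}\label{thm:wave}
Let $n\ge2$ and $2\le p<q_n$. For $R\ge1$ and $f$ with spectrum in $\An$,
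$$
\|W_Rf\|_p\lesssim R^{1/p}\|f\|_p.
$$
\end{thm}

The reason is that a maximal function sees the wave only on a graph over $\RR^n$, and a graph is too thin to carry
two transversal waves at once. So transversal interactions gain a power, which pays for the $\eps$. Gains of this
kind on fractal sets go back to Du and Zhang \cite{DZ} and, for the cone, to Harris \cite{Ha}. We combine them
with a form of the Bourgain--Guth decomposition \cite{BG} that has no loss at the finest scale.

Theorem \ref{thm:LS} enters only through Theorem \ref{thm:wave}, and only for $p\ge2+\frac1{2(n^2-1)}$. Hence
\cite{OA} is needed just for $n\ge3$, in that range of Theorems \ref{thm:wave} and \ref{thm:main}(b) and in the
corresponding sufficiency statements of Corollary \ref{cor:ae}. Theorem \ref{thm:main}(a), Theorem \ref{thm:sharp}
and all the planar results are independent of it.

\subsection*{Structure of the paper}
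Section \ref{sec:prep} collects four lemmas on waves and on the geometry of the light cone. In Section \ref{sec:proof}
we prove Theorem \ref{thm:wave} and deduce Theorem \ref{thm:main}. Section \ref{sec:counter} contains the
constructions behind Theorem \ref{thm:sharp} and the proofs of the corollaries.

\subsection*{Notation}
The constants implicit in $\lesssim$, $\simeq$ and $O(\cdot)$ may depend on $n$, on the exponents, on $\eps$ and on
$\An$. We denote by $\chi_E$ the indicator of $E$, and write $\xi=(\xi',\xi_n)$. The family of dyadic cubes of side
$2^{-j}$ in $[0,1)^{n-1}$ is $\DD_j$. Two cubes touch if their closures meet. We use freely that $L^{p,\infty}$ has an
equivalent norm for $p>1$, and that
\begin{equation}\label{sob}
\sup_{|t|\le R}|G(t)|^p\lesssim\int_{-R}^R\big(|G(t)|^p+|G'(t)|^p\big)\,dt,\qquad R\ge1,\quad 1\le p<\infty.
\end{equation}

\section{Technical preparation}\label{sec:prep}

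\subsection{Waves in a narrow sector}

For a sector of aperture $s$, the loss in Theorem \ref{thm:LS} depends only on $Rs^2$.

\begin{lema}\label{lem:sector}
Let $R^{-1/2}\le s\le1$ and $L=sR^{1/2}$. Assume that the spectrum of $f$ lies in $\An$ and in a sector of aperture
$O(s)$. Then
\begin{align}
\|W_Rf\|_p&\lesssim R^{1/p}L^{n-1}\|f\|_p,\qquad 1\le p\le\infty,\label{sec1}\\
\|W_Rf\|_{q_n}&\lesssim R^{1/q_n}L^{\eps}\|f\|_{q_n}.\label{sec2}
\end{align}
\end{lema}

\begin{proof}
After a finite smooth partition and a rotation, we may assume that $\xi_n\simeq1$ and $|\xi'|\lesssim s$ on the
spectrum. Write $f(x)=g(sx',x_n)$. The spectrum of $g$ lies in a fixed compact subset $H$ of $\{\eta_n>0\}$, and
$$
e^{it|D|}f(x)=\big(e^{is^2t\phi_s(D)}g\big)(sx',x_n+t),\qquad
\phi_s(\eta)=\frac{|\eta'|^2}{\eta_n+\sqrt{\eta_n^2+s^2|\eta'|^2}}.
$$
Near $H$ the function $\phi_s(\eta)$ is smooth in $(s^2,\eta)$, up to $s=0$.

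If $L=1$, it follows that $\|e^{it|D|}f\|_p\lesssim\|f\|_p$ for $|t|\le R$. The same holds for the $t$-derivative, so
\eqref{sob} gives \eqref{sec1}. For general $L$, split $f$ smoothly into $O(L^{n-1})$ sectors of aperture $R^{-1/2}$.

Let $B(s,L)$ be the best constant, for $g$ with spectrum in $H$, in
$$
\bigg(L^{-2}\int_{-L^2}^{L^2}\big\|e^{it\phi_s(D)}g\big\|_{q_n}^{q_n}\,dt\bigg)^{1/q_n}\le B(s,L)\|g\|_{q_n}.
$$
Undoing the scaling and using Theorem \ref{thm:LS}, we get $B(s,L)\lesssim(L/s)^{\eps/2}$ for $0<s\le1\le L$.
Thus $B(s,L)\lesssim L^\eps$ when $s\ge1/L$. When $s<1/L$, all derivatives of $\phi_s-\phi_{1/L}$ are $O(L^{-2})$
near $H$. So $e^{it(\phi_s-\phi_{1/L})}$, cut off near $H$, is an $L^{q_n}$ multiplier uniformly in $|t|\le L^2$,
and $B(s,L)\lesssim B(1/L,L)\lesssim L^\eps$. Now \eqref{sec2} follows from \eqref{sob}.
\end{proof}

\subsection{Planks and a weighted estimate}

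We parametrize the light cone by
\begin{equation}\label{cone}
(\xi,|\xi|)=\rho\,\gamma(a),\qquad\gamma(a)=\big(2a,\,1-|a|^2,\,1+|a|^2\big),\qquad a=\frac{\xi'}{|\xi|+\xi_n},
\end{equation}
where $\rho=(|\xi|+\xi_n)/2$. All cubes in the $a$-space will lie in a fixed bounded subset of $\RR^{n-1}$. For such a
cube $\tau$, let $\mathcal C(\tau)=\{\rho\gamma(a):a\in\tau,\ \rho\simeq1\}$ and
$$
\|z\|_\tau=\sup_{a\in\tau}|z\cdot\gamma(a)|,\qquad\tau^*=\{z\in\RR^{n+1}:\|z\|_\tau\le1\}.
$$
The functions $a\mapsto z\cdot\gamma(a)$ are exactly the linear combinations of $1,a_1,\dots,a_{n-1},|a|^2$. Hence
for $\tau=c+s[0,1)^{n-1}$ there is a unique linear map $\Lambda_\tau$ of $\RR^{n+1}$ such that
$$
(\Lambda_\tau z)\cdot\gamma(a)=z\cdot\gamma(c+sa).
$$
This is the Lorentz rescaling. Taylor's formula at $c$ shows that $|\Lambda_\tau z|\simeq\|z\|_\tau$, that
$\|\Lambda_\tau^{-1}\|\lesssim s^{-2}$, and that $\tau^*$ is comparable to a plank with sides
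$1\times s^{-1}\times\dots\times s^{-1}\times s^{-2}$. Composing a function with $\Lambda_\tau^{-1}$ moves the
frequency $\rho\gamma(c+sa)$ to $\rho\gamma(a)$.

We need the decoupling theorem for the cone, \cite[Theorem 1.2]{BD}.

\begin{thm}[\cite{BD}]\label{thm:BD}
Let $r=\frac{2(n+1)}{n-1}$ and divide $[0,1)^{n-1}$ into cubes $\tau$ of side $1/K$. If the spectrum of $G_\tau$ lies
within distance $O(K^{-2})$ of $\mathcal C(\tau)$, then
$\|\sum_\tau G_\tau\|_r^2\le C_\eps K^\eps\sum_\tau\|G_\tau\|_r^2$ for each $\eps>0$.
\end{thm}

In the next two lemmas $\sigma$ is a cube of side $s$, the number $L\ge1$ is a power of $2$, and $\theta$ runs over
the partition of $\sigma$ into cubes of side $s/L$. The first lemma is a conical version of an inequality that
Carbery, Iliopoulou and Wang \cite{CIW} derived from refined decoupling \cite{GIOW}. We give a direct proof.

\begin{lema}\label{lem:weight}
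Let $F=\sum_\theta F_\theta$, where $F_\theta\in L^2(\RR^{n+1})$ has spectrum within distance $O(s^2L^{-2})$ of
$\mathcal C(\theta)$. Assume that $X\subset\RR^{n+1}$ satisfies $|X\cap(y+\theta^*)|\le\eta|\theta^*|$ for all $y$ and
all $\theta$ with $F_\theta\ne0$. Then
$$
\int_X|F|^2\lesssim L^\eps\,\eta^{2/(n+1)}\sum_\theta\|F_\theta\|_2^2.
$$
\end{lema}

\begin{proof}
Let $r$ be as in Theorem \ref{thm:BD}, so that $1-2/r=2/(n+1)$. For a probability measure $\mu$ on $\RR^{n+1}$ put
$$
I(G,\mu)=\int\big(|G|^r*\mu\big)^{2/r}\big(\chi_X*\mu\big)^{1-2/r}.
$$
Then $I(F,\delta_0)=\int_X|F|^2$. Convolving the integrand with another probability measure $\mu'$ and using
H\"older's inequality, we get
\begin{equation}\label{mono}
I(G,\mu)\le I(G,\mu*\mu').
\end{equation}

Fix a power $K\ge2$ of $2$ with $K^\eps\ge C_\eps$, and a non-zero Schwartz function $\varphi$ with spectrum in the unit
ball. Let $\tau$ be a dyadic subcube of $\sigma$ of side at least $Ks/L$. Write
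$F_\tau=\sum_{\theta\subset\tau}F_\theta$, and let $\omega_\tau$ be the probability measure proportional to
$|\varphi(K^{-2}\Lambda_\tau z)|^r\,dz$. Divide $\tau$ into $K^{n-1}$ congruent cubes $\tau'$. For fixed $z$, the
functions $F_{\tau'}(y)\varphi(K^{-2}\Lambda_\tau(z-y))$ satisfy the hypothesis of Theorem \ref{thm:BD} in the
variable $\Lambda_\tau y$. Therefore, pointwise,
$$
\big(|F_\tau|^r*\omega_\tau\big)^{2/r}\le K^{2\eps}\sum_{\tau'}\big(|F_{\tau'}|^r*\omega_\tau\big)^{2/r}.
$$
By the triangle inequality in $L^{r/2}(\mu)$, this remains true with $\omega_\tau$ replaced by $\mu*\omega_\tau$.
In view of \eqref{mono},
$$
I(F_\tau,\mu)\le K^{2\eps}\sum_{\tau'}I(F_{\tau'},\mu*\omega_\tau).
$$

Start from $\sigma$ and $\delta_0$ and iterate as long as possible. Each of the final cubes contains at most $K^{n-1}$
cubes $\theta$, and we pass to these by the triangle inequality. After one more use of \eqref{mono},
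$$
\int_X|F|^2\lesssim L^{2\eps}\sum_\theta I(F_\theta,\mu_\theta),
$$
where $\mu_\theta$ is the convolution of the uniform distribution on $\theta^*$ with at most $\log_2L$ measures
$\omega_\tau$, $\tau\supset\theta$. In particular $\chi_X*\mu_\theta\le\eta$ if $F_\theta\ne0$.

It remains to bound $\int(|F_\theta|^r*\mu_\theta)^{2/r}$. Since $\|z\|_\theta\le\|z\|_\tau$ for $\tau\supset\theta$,
we have $\int\|z\|_\theta^{N}\,d\mu_\theta\lesssim(\log2L)^{N}$ with $N=10n$. Change variables by $\Lambda_\theta$.
Then $F_\theta$ has spectrum in a ball of radius $O(1)$, and
$\mu_\theta(Q)\lesssim(\log2L)^N(1+\dist(0,Q))^{-N}$ for the unit lattice cubes $Q$. As $2/r\le1$ and $2N/r>n+1$,
the Plancherel--P\'olya inequality gives
$$
\int\big(|F_\theta|^r*\mu_\theta\big)^{2/r}\le\sum_Q\mu_\theta(Q)^{2/r}\int\sup_{y\in Q}|F_\theta(z-y)|^2\,dz
\lesssim(\log2L)^{N}\|F_\theta\|_2^2.
$$
Since $\eps$ is arbitrary, the lemma follows.
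\end{proof}

\subsection{Decomposition of thin sets}

Call a measurable set $X\subset\RR^{n+1}$ \emph{thin} if $|\{t:(x,t)\in X\}|\le1$ for each $x\in\RR^n$.

\begin{lema}\label{lem:thin}
Let $A_1,A_2\subset\sigma$ and $\dist(A_1,A_2)\gtrsim s$. Each thin set can be written as $X_1\cup X_2$ so that, for
$i=1,2$, for all $y$ and for all $\theta$ meeting $A_i$,
$$
|X_i\cap(y+\theta^*)|\lesssim L^{-1/2}|\theta^*|.
$$
\end{lema}

\begin{proof}
Let $X$ be thin and let $e$ be the unit vector of the $t$-axis. Since $e\cdot\gamma(a)=1+|a|^2$, the vector
$v=\Lambda_\sigma e$ has length $\simeq1$. Applying $\Lambda_\sigma$, we may thus assume that $\sigma$ is the unit
cube, that $\dist(A_1,A_2)\gtrsim1$, and that $X$ meets each line parallel to $v$ in a set of length $O(1)$.

Tile $\RR^{n+1}$ with cubes $B$ of side $L$. By Fubini's theorem $|X\cap B|\lesssim L^n$. A slab of type $i$ in $B$ is
a set $\{z\in B:|z\cdot\gamma(a)-h|\le1\}$ with $a\in A_i$ and $h\in\RR$. Slabs of different types are uniformly
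transversal, so their intersection has measure $O(L^{n-1})$.

As long as some slab of type $1$ contains a part of measure at least $L^{n-1/2}$ of what is left of $X\cap B$, move
that part to $X_2$. This stops after $O(L^{1/2})$ steps, and the remainder goes to $X_1$. Then
$|X_i\cap S|\lesssim L^{n-1/2}$ for each slab $S$ of type $i$. For $i=1$ this is the stopping condition, and for $i=2$
it follows from the transversality.

If $\theta$ meets $A_i$, the plank $y+\theta^*$ meets $O(L)$ cubes $B$, each within a slab of type $i$. Hence
$|X_i\cap(y+\theta^*)|\lesssim L^{n+1/2}$, while $|\theta^*|\simeq L^{n+1}$.
\end{proof}

\subsection{A pointwise inequality}

As in the Whitney decomposition of \cite{TVV}, for $\tau,\tau'\in\DD_j$ we write $\tau\sim\tau'$ if these cubes do not
touch but their parents do. In the following variant of the Bourgain--Guth argument \cite{BG}, the errors made at
different scales are added rather than multiplied.

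\begin{lema}\label{lem:point}
Given complex numbers $v_\theta$, $\theta\in\DD_m$, let $v_\tau=\sum_{\theta\subset\tau}v_\theta$. Then
$$
\Big|\sum_{\theta\in\DD_m}v_\theta\Big|\le2^{n-1}\max_{\theta\in\DD_m}|v_\theta|
+4^{n-1}\sum_{j=1}^m\ \max_{\substack{\tau,\tau'\in\DD_j\\ \tau\sim\tau'}}|v_\tau v_{\tau'}|^{1/2}.
$$
\end{lema}

\begin{proof}
Let $b_j$ be the $j$th maximum in the last sum, with $b_j=0$ if there are no pairs. Put $\mathcal F_0=\DD_0$, and let
$\mathcal F_j$ consist of those children $\tau$ of cubes in $\mathcal F_{j-1}$ for which $|v_\tau|>b_j$. Two cubes of
$\mathcal F_j$ cannot be related by $\sim$. By induction they touch, so $\#\mathcal F_j\le2^{n-1}$. Hence at most
$4^{n-1}$ children are discarded at step $j$, and the sums of $v_\tau$ over $\mathcal F_{j-1}$ and over $\mathcal F_j$
differ by at most $4^{n-1}b_j$.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

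\subsection{Control of transversal interactions}

For $\tau\in\DD_j$ let
$$
S_\tau=\{\xi\in\An:\xi_n>0,\ \xi'/\xi_n\in\tau\}.
$$
Let $\psi_\tau$ be the product of a fixed bump function of $\xi_n>0$ and a bump function of $\xi'/\xi_n$ adapted to
$\frac32\tau$, with $\psi_\tau=1$ on $S_\tau$. By a linear change of variables, the kernels of $\psi_\tau(D)$ are
uniformly bounded in $L^1$.

\begin{lema}\label{lem:bil}
For each $2\le p<q_n$ there is $c>0$ with the following property. If $R=4^m$, $j\le m$, $L=2^{m-j}$, and $f_1,f_2$ have
spectra in $S_{\tau_1},S_{\tau_2}$, where $\tau_1\sim\tau_2$ are in $\DD_j$, then
$$
\Big\|\sup_{|t|\le R}\big|e^{it|D|}f_1\;e^{it|D|}f_2\big|\Big\|_{p/2}\lesssim R^{2/p}L^{-c}\|f_1\|_p\|f_2\|_p.
$$
\end{lema}

\begin{proof}
For arbitrary $g_1,g_2$ put $u_i=e^{it|D|}\psi_{\tau_i}(D)g_i$ and $T(g_1,g_2)=\sup_{|t|\le R}|u_1u_2|$. We claim that
\begin{equation}\label{bil2}
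\|T(g_1,g_2)\|_1\lesssim R\,L^{\eps-\frac1{2(n+1)}}\|g_1\|_2\|g_2\|_2.
\end{equation}

Let $F_i(x,t)=u_i(x,t)\varphi(t/R)$, where $\varphi$ is a Schwartz function with spectrum in $[-1,1]$ and
$|\varphi|\ge1$ on $[-1,1]$. Then $\|F_i\|_2^2\lesssim R\|g_i\|_2^2$. For each $x$, the function
$t\mapsto F_1F_2(x,t)$ is bounded and has spectrum in a fixed interval. By Bernstein's inequality its modulus is
comparable to its supremum on an interval of fixed length, which can be chosen measurably in $x$. Thus there is a
thin set $X$ such that $\|T(g_1,g_2)\|_1\lesssim\int_X|F_1F_2|$.

Let $A_i$ be the image of $\supp\psi_{\tau_i}$ under the map $\xi\mapsto a$ in \eqref{cone}. On bounded sets, $a$ is
a bi-Lipschitz function of $\xi'/\xi_n$. So $A_1$ and $A_2$ lie in a cube $\sigma$ of side $s\simeq2^{-j}$, and
$\dist(A_1,A_2)\gtrsim s$. Write $F_i=\sum_\theta F_{i,\theta}$ by restricting the spatial frequency to $a\in\theta$.
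The terms are orthogonal and vanish unless $\theta$ meets $A_i$. Their spectra lie within distance
$1/R\simeq s^2L^{-2}$ of $\mathcal C(\theta)$. With $X=X_1\cup X_2$ as in Lemma \ref{lem:thin}, Lemma \ref{lem:weight}
yields
$$
\int_{X_i}|F_i|^2\lesssim L^{\eps-\frac1{n+1}}\|F_i\|_2^2,\qquad i=1,2.
$$
Since $\int_X|F_1F_2|\le\|F_1\|_{L^2(X_1)}\|F_2\|_2+\|F_1\|_2\|F_2\|_{L^2(X_2)}$, we get \eqref{bil2}.

On the other hand, \eqref{sec2} and H\"older's inequality give
\begin{equation}\label{bilq}
\|T(g_1,g_2)\|_{q_n/2}\lesssim R^{2/q_n}L^\eps\|g_1\|_{q_n}\|g_2\|_{q_n}.
\end{equation}
Replace the supremum in $T$ by evaluation at a measurable $t(x)$, and apply the bilinear Riesz--Thorin theorem to
\eqref{bil2} and \eqref{bilq}. For $p<q_n$ and small $\eps$, the resulting power of $L$ is negative.
\end{proof}

Instead of \eqref{bilq} one may use the bound $\|T(g_1,g_2)\|_\infty\lesssim L^{2(n-1)}\|g_1\|_\infty\|g_2\|_\infty$,
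which follows from \eqref{sec1}. This proves Lemma \ref{lem:bil} for $p<2+\frac1{2(n^2-1)}$ without
Theorem~\ref{thm:LS}.

\subsection{Proof of Theorem \ref{thm:wave}}

We may assume that $R=4^m$ and, by a smooth partition of unity and rotations, that $f$ has spectrum in
$S_{[0,1)^{n-1}}$. Let $f_\tau=\chi_{S_\tau}(D)f$. This function arises from $\psi_\tau(D)f$ by applying $2(n-1)$
half-space multipliers, which are bounded on $L^p$. Hence, uniformly in $j$,
\begin{equation}\label{lp}
\sum_{\tau\in\DD_j}\|f_\tau\|_p^p\lesssim\sum_{\tau\in\DD_j}\|\psi_\tau(D)f\|_p^p\lesssim\|f\|_p^p,
\end{equation}
where the last bound follows by interpolation between $p=2$ and $p=\infty$.

Put $u_\tau=e^{it|D|}f_\tau$. Apply Lemma \ref{lem:point} at each point $(x,t)$, and replace the maxima by $\ell^p$ norms.
This gives
$$
\|W_Rf\|_p\lesssim\Big(\sum_{\theta\in\DD_m}\|W_Rf_\theta\|_p^p\Big)^{1/p}
+\sum_{j=1}^m\Big(\sum_{\substack{\tau,\tau'\in\DD_j\\ \tau\sim\tau'}}
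\Big\|\sup_{|t|\le R}|u_\tau u_{\tau'}|\Big\|_{p/2}^{p/2}\Big)^{1/p}.
$$
We use \eqref{sec1} with $L=1$ for the first term, and Lemma \ref{lem:bil} for the others. Each cube is related to
$O(1)$ cubes, so by \eqref{lp}
$$
\|W_Rf\|_p\lesssim R^{1/p}\Big(1+\sum_{j=1}^m2^{-c(m-j)/2}\Big)\|f\|_p\lesssim R^{1/p}\|f\|_p.
$$
This proves Theorem \ref{thm:wave}. \qed

\subsection{Control of all time scales at once}

The case $p=2$ of Theorem \ref{thm:wave} is elementary. However, its validity for one exponent $p>2$ implies that
different dyadic time scales are almost orthogonal in $L^2$.

\begin{lema}\label{lem:scales}
If $f$ has spectrum in $\An$, then for $\lambda>0$
$$
\sum_{k=0}^\infty\big|\{W_{2^k}f>2^{k/2}\lambda\}\big|\lesssim\lambda^{-2}\|f\|_2^2.
$$
\end{lema}

\begin{proof}
Fix $2<r<2+\frac1{2(n^2-1)}$ and a real $\psi\in C_c^\infty(\RR^n\setminus\{0\})$ equal to $1$ on $\An$. Let
$V(t)=e^{it|D|}\psi(D)$ and $T_kh(x)=V(t_k(x))h(x)$, where $t_k$ is a simple function with $|t_k|\le2^k$. It suffices
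to bound $\sum_k|E_k|$ for finitely many sets $E_k$ of finite measure on which $|T_kf|>2^{k/2}\lambda$. For suitable
$g_k$ with $|g_k|=\chi_{E_k}$,
\begin{equation}\label{dual}
\lambda\sum_k|E_k|\le\|f\|_2\Big\|\sum_k2^{-k/2}T_k^*g_k\Big\|_2.
\end{equation}

Let $|t|\le2^k$. Then $|T_kV(t)^*h|\le W_{2^{k+1}}(\psi^2(D)h)$. By Theorem \ref{thm:wave} and duality, $V(t)T_k^*$ has
norm $O(2^{k/r})$ on $L^{r'}$, and the same is true of its $t$-derivative. For $l\le k$, we apply \eqref{sob} on
$[-2^l,2^l]$ and obtain
$$
\|T_lT_k^*g_k\|_{r'}\lesssim2^{l/r'}2^{k/r}|E_k|^{1/r'}.
$$
Consequently,
\begin{align*}
2^{-(k+l)/2}\big|\langle T_k^*g_k,T_l^*g_l\rangle\big|&\lesssim2^{-(k-l)(1/2-1/r)}|E_k|^{1/r'}|E_l|^{1/r}\\
&\le2^{-(k-l)(1/2-1/r)}\big(|E_k|+|E_l|\big).
\end{align*}
Summing, we see that the last norm in \eqref{dual} is $\lesssim(\sum_k|E_k|)^{1/2}$.
\end{proof}

\subsection{Control of the dyadic pieces of $M^\beta$}

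Let $\beta=\beta_p$. Decompose $m_\beta=\sum_{j\ge0}\mu_j$ by a smooth dyadic partition of unity, with $\mu_0$ supported
in $[0,2]$ and $\mu_j$ in $[2^{j-1},2^{j+1}]$. Put
$$
A_jf(x,t)=\mu_j(t|D|)f(x),\qquad A_{j,*}f=\sup_{t>0}|A_jf(\cdot,t)|.
$$
The operator $A_{0,*}$ is dominated by the Hardy--Littlewood maximal operator.

\begin{lema}\label{lem:pieces}
Let $\beta=\beta_p$, $2\le p<\infty$.
\begin{itemize}
\item[(a)] For $2\le r<q_n$ one has $\|A_{j,*}f\|_r\lesssim2^{j(1/r-1/p)}\|f\|_r$.
\item[(b)] If $p=2$, then $B_Kf=\sup_{t>0}\sum_{K\le j<2K}|A_jf(\cdot,t)|$ satisfies
$$
\|B_Kf\|_{L^{2,\infty}}\lesssim K^{1/2}\|f\|_2,\qquad K=1,2,\dots
$$
\end{itemize}
\end{lema}

Item (b) is an analogue for circles of Katz's weak type bound for directional maximal operators \cite{Ka}. The triangle
inequality would give $K$ in place of $K^{1/2}$.

\begin{proof}
By the asymptotics of Bessel functions, for $j\ge1$
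$$
\mu_j(s)=2^{-j/p}\sum_\pm e^{\pm is}a_j^\pm(2^{-j}s),
$$
where the functions $a_j^\pm$ are supported in $[1/2,2]$ and uniformly smooth. By Mellin inversion,
$a_j^\pm(s)=\int_\RR b_j^\pm(v)s^{iv}\,dv$ with $|b_j^\pm(v)|\lesssim(1+|v|)^{-n-2}$. Let $P_l$ be a smooth
Littlewood--Paley projection whose multiplier equals $1$ for $2^{l-2}\le|\xi|\le2^{l+1}$. For integers $k,l$ with
$j=k+l\ge1$ define
$$
g_{k,l}=\sup_{2^k\le t\le2^{k+1}}|A_jf(\cdot,t)|.
$$
Then
\begin{equation}\label{mellin}
g_{k,l}\lesssim2^{-(k+l)/p}\int_\RR W_{2^{k+1}}\big(|D|^{iv}P_lf\big)\frac{dv}{(1+|v|)^{n+2}}.
\end{equation}

Rescaling the frequency $2^l$ to $1$ turns $W_{2^{k+1}}$ into $W_{2^{j+1}}$. Since
$\||D|^{iv}P_lf\|_r\lesssim(1+|v|)^n\|P_lf\|_r$, Theorem \ref{thm:wave} gives
$\|g_{k,l}\|_r\lesssim2^{j(1/r-1/p)}\|P_lf\|_r$. Now (a) follows from the bounds
$(A_{j,*}f)^r\le\sum_lg_{j-l,l}^r$ and $\sum_l\|P_lf\|_r^r\lesssim\|f\|_r^r$.

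Let $p=2$ and fix $l$. Regard $g_{k,l}(x)$ as a function of $(x,k)$, with counting measure in $k\ge1-l$. By
\eqref{mellin} and the rescaled Lemma \ref{lem:scales}, its $L^{2,\infty}$ norm is $O(\|P_lf\|_2)$. Summing in $l$,
$$
d(\lambda):=\sum_{k+l\ge1}|\{g_{k,l}>\lambda\}|\lesssim\lambda^{-2}\|f\|_2^2.
$$
If $B_Kf(x)>1$, then some $K$ of the numbers $g_{k,l}(x)$ have sum greater than $1$. This implies
$\sum_{k,l}(g_{k,l}(x)-\frac1{2K})_+>\frac12$, so
$$
|\{B_Kf>1\}|\le2\sum_{k,l}\int\Big(g_{k,l}-\frac1{2K}\Big)_+=2\int_{1/(2K)}^\infty d(\lambda)\,d\lambda
\lesssim K\|f\|_2^2.
$$
By homogeneity this is (b).
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

The kernels have compact support, so it is enough to consider $f\in L^2$. Then
$M^\beta f(\cdot,t)=\sum_jA_jf(\cdot,t)$ in $L^2$.

\noindent\textbf{Case 1.} $p=2$. We may assume that $\lambda=1$. Fix $2<r<2+\frac1{2(n^2-1)}$. For $K=2^k$, $k\ge0$,
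let $f_K=f\chi_{\{|f|>2^{K/4}\}}$. Then
$$
M^\beta_*f\le A_{0,*}f+\sum_KB_Kf_K+\sum_KB_K(f-f_K).
$$
By Lemma \ref{lem:pieces}(b), the sum of the first two terms has $L^{2,\infty}$ norm
$$
\lesssim\|f\|_2+\sum_KK^{1/2}\|f_K\|_2\lesssim\NN(f).
$$
By Lemma \ref{lem:pieces}(a), the third term has $L^r$ norm
$$
\lesssim\sum_K2^{-\frac K2(1-\frac2r)}\|f-f_K\|_r\le\sum_K2^{-\frac K4(1-\frac2r)}\|f\|_2^{2/r}\lesssim\|f\|_2^{2/r}.
$$
Therefore $|\{M^\beta_*f>1\}|\lesssim\NN(f)^2+\|f\|_2^2\lesssim\NN(f)^2$.

\noindent\textbf{Case 2.} $2<p<q_n$. We use Bourgain's summation argument \cite{Bo1}. Fix $r<q_n$ slightly larger
than $p$, and let $|f|\le\chi_E$. Apply Lemma \ref{lem:pieces}(a) with exponent $2$ for $j<J$ and with exponent $r$ for
$j\ge J$. For any integer $J\ge0$,
$$
|\{M^\beta_*f>\lambda\}|\lesssim\big(\lambda^{-2}2^{J(1-2/p)}+\lambda^{-r}2^{J(1-r/p)}\big)|E|,
$$
and the first term is absent if $J=0$. Take $2^J\simeq\lambda^{-p}$ when $\lambda<1$, and $J=0$ otherwise. The
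right-hand side is then $O(\lambda^{-p}|E|)$, which gives (b).

\noindent\textbf{Convergence.} We may assume that $f\in\XX_p$. The means of $C_c^\infty$ functions converge everywhere,
and for $p>2$ such functions are dense in $\XX_p$. Let $p=2$ and fix $\lambda>0$. Then $\NN(f/\lambda)<\infty$, so
$\NN(f\chi_{\{|f|>T\}}/\lambda)\to0$ as $T\to\infty$. For fixed $T$, approximate $f\chi_{\{|f|\le T\}}$ in $L^2$ by
$h\in C_c^\infty$ with $|h|\le T$. Then $\NN((f\chi_{\{|f|\le T\}}-h)/\lambda)\to0$, because the number of non-zero terms
in this series stays bounded. Applying (a) to both errors, we conclude that the set where
$\limsup_{t\to0}|M^\beta f(\cdot,t)-f|>4\lambda$ has measure zero. \qed

\begin{remark}\label{rem:cont}
The same approximation shows that for $f\in\XX_p$ and a.a.\ $x$, the function $M^\beta f(x,\cdot)$ is a uniform limit of
continuous functions. So it extends continuously to all $t\ge0$. For circular means, Theorem \ref{thm:main}(a) holds with
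the supremum over all radii. To see this, majorize $|f|$ by a lower semicontinuous function, whose means are lower
semicontinuous in $t$.
\end{remark}

\section{Counterexamples}\label{sec:counter}

\subsection{A Perron tree for circles}

Besicovitch sets were applied to the circular maximal operator in \cite{STW}. We use the description of the Perron tree
by binary digits found in Keich \cite{Ke}, but let each generation have its own length. Equal lengths give an example of
the kind used in \cite{STW}, while rapidly decreasing ones imitate Stein's radial example \cite{Stein}.

\begin{lema}\label{lem:tree}
Let $b_1\ge\dots\ge b_N>0$ and $b_i\le16^{-i}$. There are disjoint open sets $F_1,\dots,F_N\subset(-1,1)^2$ with
$|F_i|\le8b_i^2$ such that each point of $Q_0=[0,1]\times[-3,-2]$ is the center of a circle of radius at most $5$ which
meets every $F_i$ in an arc of length at least $b_i$.
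\end{lema}

\begin{proof}
Put $y_i=b_i+\dots+b_N$, and $y_i=0$ for $i>N$. For $a\in[0,1)$ with binary digits $e_i$, consider the line
$$
\ell_a(u)=\sum_{i\ge1}e_i2^{-i}(u-y_i)=au-d(a),\qquad d(a)=\sum_{i\le N}e_i2^{-i}y_i.
$$
Let $F_m$ be the set of points $(u,v)$ such that $y_{m+1}<u<y_m$ and
$$
\Big|v-\sum_{i\le m}e_i2^{-i}(u-y_i)\Big|<2^{2-m}b_m\qquad\text{for some } e\in\{0,1\}^m.
$$
Then $|F_m|\le8b_m^2$. For such $u$ and $i>m$ we have $0\le u-y_i\le(i-m)b_m$. So the terms with $i>m$ contribute at
most $2^{1-m}b_m$ to $\ell_a(u)$. Thus $(u,v)\in F_m$ whenever $y_{m+1}<u<y_m$ and $|v-\ell_a(u)|\le2^{-m}b_m$ for some
$a$.

Let $x=(x_1,-h)\in Q_0$. The step function $d$ satisfies $0\le d\le y_1\le1/15$, and its jumps
$2^{-i}y_i-\sum_{j>i}2^{-j}y_j$ are non-negative. Hence $a\mapsto a(h-d(a))$ is piecewise linear, has only downward
jumps, starts from $0$ and ends above $1$. So it takes the value $x_1$ at some $a$. This means that the circle centered
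at $x$ and passing through $(0,-d(a))$ is tangent there to $\ell_a$. Its radius lies in $[1.9,5]$, and so its upper arc
over $0\le u\le1$ is the graph of a function $v(u)$ with $|v''|\le1$. Since
$$
y_m\le\sum_{i\ge m}(b_mb_i)^{1/2}\le\tfrac43\,4^{-m}b_m^{1/2},
$$
we have $|v(u)-\ell_a(u)|\le y_m^2/2\le2^{-m}b_m$ for $0\le u\le y_m$. Therefore the arc over $(y_{m+1},y_m)$ lies in
$F_m$.
\end{proof}

\subsection{Repeated focusing}

In this subsection
$$
\beta=\beta_{q_n}=-\frac{(n-1)^2}{2n},\qquad M=M^\beta,\qquad Q=[0,1]^n.
$$
This $\beta$ is not an integer, so the constant in \eqref{kernel} is real and non-zero. Formula \eqref{kernel} holds
literally when $f$ is smooth and supported in the open ball $B(x,t)$.

We use the classical configuration in which a thin spherical cap focuses on a tube. At the present order, caps of total
measure $\alpha^{q_n}$ raise the maximal function by $\alpha$ on a set of measure about $1$. This can be done at
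arbitrarily fine scales, and hence repeated. For a real $f\in C_c^\infty$ and a compact interval $I\subset(1,2)$, write
$S_If(x)=\max_{t\in I}Mf(x,t)$.

\begin{lema}\label{lem:step}
There are $c_0,c_1\in(0,1)$ with the following property. Let $f$ and $I$ be as above, $|\supp f|\le c_0$,
$0<\alpha\le c_1$ and $\eta>0$. Then there exist a compact interval $I'\subset(1,2)$, a set $V\subset Q$ with
$|V|\ge c_0/2$, and finitely many smooth functions $0\le h_i\le1$ such that:
\begin{itemize}
\item[(i)] the supports of the $h_i$ are disjoint, lie in $[-3,4]^n\setminus\supp f$, and have total measure
$O(\alpha^{q_n})$;
\item[(ii)] if $h=\sum_i\pm h_i$ with independent uniform signs and $Z=S_{I'}(f+h)-S_If$, then
$\mathbb E\max(-Z(x),0)\le\eta$ for $x\in Q$, and $\mathbb P(Z(x)\ge c_1\alpha)\ge1/4$ for $x\in V$.
\end{itemize}
\end{lema}

\begin{proof}
The classical spherical maximal operator is bounded on $L^3$, by \cite{Stein,Bo2}. So we can fix $c_0\le1/8$ such that
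$\int_QM^0_*\chi_Y\le1/8$ whenever $|Y|\le2c_0$. The constant $c_1$ will be small, depending only on $n$. We may assume
that $\eta\le c_1\alpha$.

Choose a measurable $r\colon Q\to I$ with $Mf(x,r(x))=S_If(x)$. By uniform continuity there is $\eps>0$ such that
$I'=I+[-\eps,\eps]\subset(1,2)$ and
\begin{equation}\label{cont}
Mf(x',t)\ge S_If(x')-\eta/2\qquad\text{if } x\in Q,\ |x'-x|\le\eps,\ |t-r(x)|\le\eps.
\end{equation}
Let $\delta>0$ be small depending on all these data. Define $\vartheta$ and $\ell$ by
$$
\delta^\beta\vartheta^{n-1}=\alpha,\qquad\ell=\delta\vartheta^{-2}=\alpha^{-2/(n-1)}\delta^{1/n}.
$$
Both tend to $0$ with $\delta$. For $x\in Q$ and $e\in S^{n-1}$ consider the tube and the cap
\begin{align*}
\Pi(x,e)&=\{x+v:|v\cdot e|<\ell,\ |v-(v\cdot e)e|<\ell\vartheta\},\\
\Sigma(x,e)&=\{x+\rho\omega:|\rho-r(x)|<\delta,\ \omega\in S^{n-1},\ |\omega-e|<\vartheta\}.
\end{align*}
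Then $|\Sigma|\simeq\delta\vartheta^{n-1}$ and $|\Sigma|/|\Pi|\simeq\delta\ell^{-n}=\alpha^{q_n}$. For $v$ and $\omega$ as
above, $v\cdot\omega=v\cdot e+O(\delta)$, and the component of $v$ orthogonal to $\omega$ has squared length
$O(\ell^2\vartheta^2)=O(\delta)$. Hence
\begin{equation}\label{focus}
|y-x'|=r(x)-(x'-x)\cdot e+O(\delta),\qquad x'\in\Pi(x,e),\quad y\in\Sigma(x,e).
\end{equation}

We select pairs $(\Pi_i,\Sigma_i)=(\Pi(x_i,e_i),\Sigma(x_i,e_i))$ one at a time. Put
$$
V_i=\bigcup_{j<i}\Pi_j,\qquad Y_i=\supp f\cup\bigcup_{j<i}\overline{\Sigma_j}.
$$
We require that at least half of $\Pi_i$ lie outside $V_i$, and at least half of $\Sigma_i$ outside $Y_i$. Such a choice
is possible as long as $|V_i|<c_0$. Indeed, then $\sum_{j<i}|\Pi_j|\le2c_0$, and so $|Y_i|\le2c_0$ if $c_1$ is small.
The average of
$$
\frac{|\Pi(x,e)\cap V_i|}{|\Pi(x,e)|}+\frac{|\Sigma(x,e)\cap Y_i|}{|\Sigma(x,e)|}
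$$
over $Q\times S^{n-1}$ is therefore at most $|V_i|+\int_QM^0_*\chi_{Y_i}\le1/4$. We stop when the union of the tubes first
has measure at least $c_0$, and let $V$ be its intersection with $Q$. Then $|V|\ge c_0-O(\ell)\ge c_0/2$ and
$\sum_i|\Sigma_i|\lesssim\alpha^{q_n}$. Take a smooth $0\le h_i\le1$, compactly supported in $\Sigma_i\setminus Y_i$, with
$\int h_i\ge|\Sigma_i|/4$. This gives (i).

Let $x'\in V\cap\Pi_i$. By \eqref{focus} there is $t$ with $|t-r(x_i)|\le\eps$ such that $t-|y-x'|\simeq\delta$ for all
$y\in\Sigma_i$. By \eqref{kernel},
$$
|Mh_i(x',t)|\simeq\delta^{\beta-1}\int h_i\simeq\alpha,
$$
and we let $c_1$ be so small that the left-hand side is at least $2c_1\alpha$. The sign of $h_i$ makes this
contribution to $Mh(x',t)$ positive with probability $1/2$. Independently, the sum of the other contributions is
non-negative with probability at least $1/2$. When both happen, \eqref{cont} gives $Z(x')\ge c_1\alpha$.

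Finally, let $\varphi$ be a smooth probability density supported in $[-\eps,\eps]$. By \eqref{cont}, for $x\in Q$,
$$
Z(x)\ge-\frac\eta2+\int Mh(x,t)\varphi(t-r(x))\,dt.
$$
The multiplier $\int m_\beta(t|\xi|)\varphi(t-r)\,dt$ decays rapidly, uniformly in $r\in I$. So its kernel is bounded by a
constant $C$ independent of $\delta$. The last integral thus has second moment at most $C^2\sum_i|\Sigma_i|^2$, which tends
to $0$ with $\delta$. This proves (ii).
\end{proof}

\begin{propo}\label{prop:corner}
For each $N\ge1$ there is a real $f\in C^\infty$, supported in $[-3,4]^n$, such that $|f|\le1$ and
$$
\Big|\Big\{x\in Q:\sup_{1<t<2}Mf(x,t)\ge N\Big\}\Big|\ge c_0/4.
$$
\end{propo}

\begin{proof}
Put $\Phi(f,I)=\int_Q\min(S_If,N+1)$. Suppose that $|f|\le1$, $|\supp f|\le c_0$ and
$|\{x\in Q:S_If\ge N\}|<c_0/4$. Apply Lemma \ref{lem:step} with $\eta=c_0c_1\alpha/32$. The set $V\cap\{S_If<N\}$ has
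measure at least $c_0/4$, so
$$
\mathbb E\,\Phi(f+h,I')\ge\Phi(f,I)+\frac{c_0}4\cdot\frac{c_1\alpha}4-\eta=\Phi(f,I)+\frac{c_0c_1\alpha}{32}.
$$
Fix signs realizing this gain and replace $(f,I)$ by $(f+h,I')$. By the disjointness of supports, still $|f+h|\le1$.

Start from $f=0$ and repeat. Since $\Phi\le N+1$, only $O(N/\alpha)$ steps can be made. During these steps
$|\supp f|\lesssim N\alpha^{q_n-1}$, so $|\supp f|\le c_0$ if $\alpha$ is small. Hence the process ends only when the desired
inequality holds.
\end{proof}

\subsection{Proof of Theorem \ref{thm:sharp}}

We return to $\beta=\beta_p$.

\noindent\textbf{Part (a), $p=2$.} For $K=2^k$ let $a_k=\|f\chi_{\{2^K<|f|\le2^{2K}\}}\|_2$. For finite functions with
bounded support, a change in the order of summation shows that
\begin{equation}\label{blocks}
f\in\XX_2\iff\sum_k2^{k/2}a_k<\infty.
\end{equation}
Thus the numbers $s_k=\min(2^{k/2}a_k,1)$ have infinite sum.

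Let $k\ge3$ and $s_k>0$. For $K\le l<2K$, cut from the set $E_l=\{2^l<|f|\le2^{l+1}\}$ as many disjoint pieces of measure
$(s_k2^{-l}/4K)^2$ as possible. Their total number is at least
$$
\frac{16K^2}{s_k^2}\sum_{K\le l<2K}4^l|E_l|-K\ge\frac{4K^2a_k^2}{s_k^2}-K\ge3K.
$$
Keep $K/8$ of them. To a piece $P\subset E_l$ attach the height $h=2^l$ and the length $b=(|P|/8)^{1/2}$. Then
$b\le2^{-K}$ and $hb\simeq s_k/K$. Summing over the pieces kept for all $k$, we get
$$
\sum hb=\infty,\qquad\sum h^2b^2<\infty.
$$
Any finite family of pieces, ordered so that $b_1\ge b_2\ge\dots$, satisfies $b_i\le16^{-i}$. Indeed, if $K$ is the largest
value occurring among the first $i$ pieces, then $i\le K/4$ and $b_i\le2^{-K}$.

Choose disjoint finite families $\mathcal P_\nu$, $\nu\ge1$, with $\sum_{\mathcal P_\nu}hb\ge\nu$. Apply
Lemma~\ref{lem:tree} to $\mathcal P_\nu$ and put $g_\nu=\sum_ih_i\chi_{F_i}$. At each point of $Q_0$, some circular mean of
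$g_\nu$ of radius at most $5$ is at least $\nu/(10\pi)$. Divide $[0,1]^2$ into $\nu^2$ squares homothetic to $Q_0$, and
transport $g_\nu$ by each of these homotheties. Let $g$ be the supremum of all the resulting functions, over all $\nu$.

The copies of $F_i$ have total measure at most $8b_i^2$, which is the measure of the corresponding piece. So
$|\{g>\lambda\}|\le|\{|f|>\lambda\}|$ and $g\in L^2$. Clearly $g$ has bounded support. At each point of $[0,1]^2$, some
circular mean of $g$ of radius at most $5/\nu$ is at least $\nu/(10\pi)$. Since $g$ is lower semicontinuous, nearby
rational radii give at least half of this. This settles the case $n=2$.

For any $n$ we have $m_{\beta_2}=J_0$. So on functions of $(x_1,x_2)$ the operator $M^{\beta_2}$ is the circular mean, and
for $n\ge3$ we may take $g(x_1,x_2)\chi_{[0,1]^{n-2}}(x_3,\dots,x_n)$.

\noindent\textbf{Part (a), $p>2$.} With $E_l$ as above, $\sum_{l\ge1}2^l|E_l|^{1/p}=\infty$. Put
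$b_l=\min(|E_l|,2^{-lp})$ and choose disjoint finite sets $I_\nu$ of positive integers with
$\sum_{l\in I_\nu}2^lb_l^{1/p}\ge\nu$. Let $g_\nu$ be the $1$-periodic extension of $\max_{l\in I_\nu}2^l\chi_{(0,b_l)}$,
and note that this maximum is at least half of the corresponding sum. Define
$$
g(x)=\chi_{[0,1]^n}(x)\sup_\nu g_\nu(\nu x_1).
$$
Then $g\in L^2$, and its distribution function is at most that of $f$. Let $x\in(0,1)^n$ and let $t$ be small. By
Poisson's integral for Bessel functions,
$$
M^\beta g(x,t)\gtrsim\int_{-1}^1g_\nu\big(\nu(x_1-tu)\big)(1-u^2)^{1/p-1}\,du.
$$
The right-hand side is continuous in $t$. For $t\in[1/\nu,2/\nu]$ with $\nu(x_1-t)\in\mathbb Z$, it is
$\gtrsim\int_0^1g_\nu(w)w^{1/p-1}\,dw\gtrsim\nu$.

\noindent\textbf{Part (b).} Here $\beta\le\beta_{q_n}$. If the inequality is strict, Sonine's formula expresses
$M^{\beta_{q_n}}f(x,t)$ as an average of $M^\beta f(x,ut)$, $0<u<1$, with respect to a probability measure. Thus
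Proposition \ref{prop:corner} holds for $M^\beta$, with the supremum over $0<t<2$. Let $f_k$ be the function obtained for
$N=4^k$, extended with period $10$ in each variable. Put
$$
g=\sum_{k\ge1}\pm\,g_k,\qquad g_k(x)=2^{-k}f_k(2^kx),
$$
with independent uniform signs. This is a continuous periodic function. Since $m_\beta$ is bounded, for a.a.\ $x$ the
series $\sum_k|M^\beta g_k(x,t)|$ converges for all rational $t$.

For a fixed positive proportion of the points $x$ of the torus, there is a rational $t<2^{1-k}$ with
$M^\beta g_k(x,t)\ge2^{k-1}$. Whatever the other signs are, one choice of the $k$th sign then gives
$|M^\beta g(x,t)|\ge2^{k-1}$. So the events
$$
\sup_{t<2^{1-k}}|M^\beta g(x,t)|\ge2^{k-1}
$$
have measure bounded below in the product of the torus and the space of signs. On a set of positive measure, infinitely
many of them occur. By Fubini's theorem, for some choice of signs the set
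$E=\{x:\limsup_{t\to0}|M^\beta g(x,t)|=\infty\}$ has positive measure.

Removing finitely many of the smooth terms $g_k$ does not change $E$. Hence $E$ is invariant under translations by
$10\cdot2^{-k}\mathbb Z^n$ for every $k$, and therefore it has full measure. \qed

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{cor:circ}]
The bound in (a) is Theorem \ref{thm:main}(a) for $f=\chi_E$. For its sharpness, use Lemma \ref{lem:tree} with
$b_1=\dots=b_N=16^{-N}$ and put $E=\bigcup_iF_i$. Then $M^0_*\chi_E>\lambda$ on $Q_0$ for some $\lambda\simeq N16^{-N}$,
while $\lambda^{-2}|E|\lesssim1/N$.

For (b), let $w_k=w(2^{2^k})$. The integral is finite exactly when $\sum_k2^k/w_k<\infty$. In that case \eqref{blocks} and
the Cauchy--Schwarz inequality show that each admissible $f$ is locally in $\XX_2$. Otherwise there are $a_k\ge0$ with
$\sum_kw_{k+1}a_k^2<\infty$ and $\sum_k2^{k/2}a_k=\infty$. Let
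\begin{equation}\label{lac}
f=\sum_k2^{2^{k+1}}\chi_{G_k},\qquad|G_k|=4^{-2^{k+1}}a_k^2,
\end{equation}
with disjoint $G_k$ in a bounded set. Then $f^2w(f)\in L^1$ and $f\notin\XX_2$, so Theorem~\ref{thm:sharp}(a) applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ae}]
If the condition in (a) holds, there is $r\le p$ with $2\le r<q_n$ and $\beta>\beta_r$. Then $L^p_{\rm loc}\subset
L^r_{\rm loc}$, and $M^\beta_*$ is bounded on $L^r$, as recalled in Section~\ref{sec:prel}. So the means converge. If the
condition fails, then $\beta=\beta_r$ with $r\ge q_n$ or $p\le r<q_n$. In the first case use Theorem \ref{thm:sharp}(b).
In the second, use Theorem \ref{thm:sharp}(a) with $f\in L^p\setminus\XX_r$.

In (b), the sufficiency is Theorem \ref{thm:main}(b). Restricted weak type is equivalent to boundedness from $L^{p,1}$ to
$L^{p,\infty}$. For $p\ge q_n$ this contradicts Theorem \ref{thm:sharp}(b), after multiplying $g$ by a cutoff. For $p=2$ it
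contradicts Theorem \ref{thm:sharp}(a), since the function \eqref{lac} with $a_k=2^{-k/2}$ lies in
$L^{2,1}\setminus\XX_2$.
\end{proof}

\begin{remark}
Proposition \ref{prop:corner} superposes many widely separated frequencies. It does not decide whether the single
frequency estimate of Theorem \ref{thm:wave} survives at $p=q_n$ as a restricted weak type bound. We leave this question
open.
\end{remark}

\end{document}
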